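\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\lb}{\mathrm{lb}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Pile}{\textsc{Pile}}

\begin{document}

\title{Non-Preemptive Job Shop Scheduling\\ within a Nearly Logarithmic Factor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the classical job shop problem, operations have arbitrary lengths, cannot be interrupted, and may use the same machine repeatedly. Since the 1990s the best approximation ratio for the makespan has been the square of a logarithm, up to lower-order factors, while the known hardness is about one logarithm. We show that the right exponent is one. Let $\lb$ be the larger of the maximum machine load and the maximum job length, and let each job have at most $\mu$ operations. We find, in expected polynomial time, a schedule of length $O(\lb\log\mu\log\log\mu)$. The ratio does not depend on the number of jobs or machines. We also give instances that need length $\Omega(\lb\log\mu)$, and an $O(\log\mu)$-approximation for total weighted completion time.

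The method resembles the work of Haeupler, Saha and Srinivasan on the distribution associated with the Lov\'asz Local Lemma: enforce only a core of the constraints, and use witness trees to show that the other bad events remain unlikely. Here the machine constraints are the core, and the other events are missed deadlines.
\end{abstract}

\section{Introduction}

A \emph{job shop} consists of $n$ jobs and $m$ machines. A job is a sequence of at most $\mu$ operations, each with a machine and a positive integer length. The operations of a job must be performed in order, an operation cannot be interrupted, and a machine performs one operation at a time. The \emph{makespan}, or length, of a schedule is the time at which its last operation ends. It is at least $\lb=\max(C,D)$, where $C$ is the largest total length of the operations on one machine and $D$ is the largest total length of one job. There are two basic questions. How far can the optimum be from $\lb$? And how well can it be approximated? The approximability of the job shop is on the list of open problems of Schuurman and Woeginger \cite{SW}; see also \cite{Bansal}.

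A job shop is \emph{acyclic} if no job uses a machine twice. Leighton, Maggs and Rao \cite{LMR} used the Lov\'asz Local Lemma (LLL) to show that acyclic job shops with unit lengths have schedules of length $O(\lb)$. For acyclic job shops with arbitrary lengths, Feige and Scheideler \cite{FS} proved an upper bound of $O(\lb\log\lb\log\log\lb)$ and a lower bound of $\Omega(\lb\log\lb/\log\log\lb)$. Czumaj and Scheideler \cite{CS} gave an algorithmic version of the upper bound. Mastrolilli and Svensson \cite{MS} showed that, for each $\epsilon>0$, there is no $O(\log^{1-\epsilon}\lb)$-approximation unless $\mathrm{NP}$ has zero-error quasi-polynomial-time algorithms. So the acyclic case is understood up to lower-order factors.

The general case has not been. Shmoys, Stein and Wein \cite{SSW} obtained the ratio $O(\log^2(m\mu)/\log\log(m\mu))$. Goldberg, Paterson, Srinivasan and Sweedyk \cite{GPSS} improved it to
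\[
O\!\left(\frac{\log^2(m\mu)}{(\log\log(m\mu))^2}\right),
\]
which is the best published bound that we know of. The two logarithms have different sources:
\begin{description}
\item[(a)] a long operation blocks its machine for the duration of many short ones; and
\item[(b)] when jobs return to the same machines, a few random delays decide very many collisions, so the concentration that the LLL needs in \cite{LMR,FS} is lost. Even for unit lengths, the ratio in \cite{BKS} is $O(\log m/\log\log m)$.
\end{description}
We show that (a) really costs a logarithm, and that (b) costs at most an iterated logarithm.

Our approach resembles an idea of Haeupler, Saha and Srinivasan (HSS) \cite{HSS}. They showed that an event which the Moser--Tardos algorithm \cite{MT} never examines is still not much more likely in its output than under independent sampling. One may therefore enforce a \emph{core} of the constraints and leave the rest to a union bound. We take the machine constraints as the core, and enforce them by making jobs wait. The difficulty is that one wait causes others, so that whether a job meets its deadline may depend on the entire instance.

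To get around this, we use a waiting rule under which the state of the shop has the same explicit distribution at all times. The state is a random \emph{heap}, the kind of object that records a run of the Moser--Tardos algorithm. A witness-tree argument like that of HSS applies to it. Moreover, a missed deadline is visible in the first or the last state of the run. Thus the jobs that miss their deadlines obey a product bound, and all the later steps are union bounds based on it.

\subsection{Schedules that finish all jobs}

\noindent\emph{Upper bound:} Every job shop has a schedule of length $O(\lb\log\mu\log\log\mu)$, and one can be found in expected polynomial time (Theorem~\ref{thm:main}). Since $\mu\le\lb$, the bound of Feige and Scheideler for acyclic instances holds for all instances.

\smallskip\noindent\emph{Lower bound:} There are job shops with $\mu\to\infty$ in which every schedule has length $\Omega(\lb\log\lb)$, and hence $\Omega(\lb\log\mu)$ (Theorem~\ref{thm:lower}). The construction is short and uses repeated visits. We know of no earlier bound above $\Omega(\lb\log\lb/\log\log\lb)$.

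\smallskip
So the worst ratio between the optimum and $\lb$ is $\log^{1+o(1)}\lb$. Under the assumption of \cite{MS}, the best approximation ratio also has exponent one. This settles the exponent in both questions. It does not give the exact order: a factor $\log\log\mu$ remains between our two bounds.

\subsection{Schedules that finish most jobs}

For total weighted completion time it is enough to finish each job early with constant probability. Queyranne and Sviridenko \cite{QS} transferred the known makespan ratios to this objective, which again gives a squared logarithm. We obtain $O(\log\mu)$, and this is the exact order of the gap of the linear program that we round (Section~\ref{sec:sum}).

\subsection{Preliminaries \& Framework}

Logarithms are to base $2$. As $\mu$ is only an upper bound, we may assume $\mu\ge4$. A random set $F$ is \emph{$\delta$-spread} if $\Pr[S\subseteq F]\le\delta^{|S|}$ for every set $S$.

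We will need jobs that use several machines at once. An \emph{$(\ell,w,c)$-system}, for positive integers $\ell,w,c$, is a set $V$ of \emph{tasks}. Each task is a sequence of $\ell$ \emph{steps}, each step is a set of at most $w$ machines, and each machine lies in at most $c$ steps in total. Steps may be empty, so shorter tasks can be padded. A \emph{schedule of length $T$} for a set of tasks assigns their steps to slots $1,\dots,T$, strictly increasing along each task, so that steps in the same slot are disjoint. A \emph{partial schedule} is a schedule for some of the tasks; the others are \emph{unfinished}. Deleting tasks from a schedule leaves a schedule. A job shop with unit lengths and $\lb\le L$ is an $(L,1,L)$-system.

\subsection{Review of the LLL-Distribution and of Heaps}

Let $\mathcal A$ be a family of events determined by independent variables, and let $N(B)$ be the set of members of $\mathcal A$, other than $B$, that share a variable with the event $B$. Suppose that numbers $x_A\in(0,1)$ satisfy $\Pr[A]\le x_A\prod_{A'\in N(A)}(1-x_{A'})$ for all $A\in\mathcal A$. HSS proved that any event $B$ determined by these variables holds in the output of the Moser--Tardos algorithm with probability at most
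\[
\Pr[B]\prod_{A\in N(B)}(1-x_A)^{-1}.
\]
Their proof explains an occurrence of $B$ by a witness tree rooted at $B$, and sums over such trees by comparison with a branching process. We give a similar argument in our setting, so the paper does not depend on the theorem itself.

Heaps are due to Viennot \cite{Viennot}. They appear in the study of the LLL as stable set sequences \cite{KS} and as witness DAGs \cite{HH}. Our waiting rule is a discrete version, for steps with several machines, of the last-come-first-served networks with product-form stationary laws described by Kelly \cite{Kelly}. Product-form networks were used to bound packet delays by Harchol-Balter and Wolfe \cite{HW}. Other borrowed ideas are credited where they are used.

\section{The Heap Distribution}\label{sec:heap}

Fix an $(\ell,w,c)$-system. A \emph{piece} is a pair $(j,x)$, where $j\in V$ and $1\le x\le\ell+1$. Its \emph{footprint} is the union of steps $x-1$ and $x$ of task $j$, where steps $0$ and $\ell+1$ are empty. Two pieces \emph{meet} if their footprints intersect. A footprint has at most $2w$ machines and a machine lies in at most $2c$ footprints. So a piece meets at most $\Gamma:=4wc$ pieces.

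A \emph{heap on $U\subseteq V$} is a set of pieces belonging to distinct tasks of $U$, together with an acyclic orientation of the graph that joins pieces that meet. An arrow from one piece to another means that the first lies above the second. A \emph{pyramid with apex $j$} is a heap that contains a piece of $j$ from which all its pieces can be reached along arrows. We write $|H|$ for the number of pieces of a heap $H$, and $U-H$ for the set of tasks of $U$ with no piece in $H$.

Each pyramid $P$ has a witness tree $\tau(P)$, rooted at its apex piece. The \emph{depth} of a piece is the length of a longest directed path to it from the root. The parent of a piece of depth $h\ge1$ is the first piece, in some fixed order, that has depth $h-1$ and meets it. Every arrow goes from smaller to larger depth, so $\tau(P)$ determines $P$.

For $0<z\le1/(4\Gamma)$, consider the following branching process. The root is a uniformly random piece of $j$. Each node takes each piece that meets it as a child, independently with probability $2z$.

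\begin{lemma}\label{lem:tree}
For each pyramid $P$ with apex $j$, the process produces $\tau(P)$ with probability at least $z^{|P|}/(2z(\ell+1))$. Consequently $\sum_P z^{|P|}\le 2z(\ell+1)$, where the sum is over these pyramids.
\end{lemma}

\begin{proof}
Let $k=|P|$. The process must choose the right root, accept $k-1$ specified children, and reject at most $k\Gamma$ others. Since $(1-2z)^\Gamma\ge1-2z\Gamma\ge1/2$, this has probability at least $(\ell+1)^{-1}(2z)^{k-1}2^{-k}$, as claimed. Different pyramids have different trees, so these probabilities sum to at most one.
\end{proof}

Give each task $j$ a weight $z_j>0$. Let $z(H)$ be the product of the weights of the tasks in a heap $H$, and let $Z(U)$ be the sum of $z(H)$ over all heaps on $U$, including the empty one.

A heap that contains a piece of $j$ splits into the pyramid $P$ reachable from that piece and a heap on $U-P$. All arrows between the two parts point into $P$. Conversely, placing any heap on $U-P$ above $P$ gives a heap that splits in this way. Hence, for $j\in U$,
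\begin{equation}\label{eq:split}
Z(U)=Z(U\setminus\{j\})+\sum_P z(P)\,Z(U-P),
\end{equation}
where $P$ ranges over the pyramids on $U$ with apex $j$. Put
\[
z^*=\frac1{4\Gamma+2\ell+2},\qquad R=\frac{2^{13}}{z^*}=O(\ell+wc).
\]
The \emph{heap distribution} chooses a heap $H$ on $V$ with probability proportional to $R^{-|H|}$. The next theorem is our counterpart of the HSS bound.

\begin{theorem}\label{thm:spread}
Under the heap distribution, the set of tasks that have a piece in the heap is $2^{-12}$-spread.
\end{theorem}

\begin{proof}
If all weights are at most $z^*$, then Lemma~\ref{lem:tree} gives $\sum_P z(P)\le2z^*(\ell+1)\le1$. So \eqref{eq:split} gives $Z(U)\le2Z(U\setminus\{j\})$.

Fix $S\subseteq V$, and let $\pi$ be the probability that every task of $S$ is in the heap. Let $Z$ refer to the weights $1/R$. Let $Z'$ refer to the same weights, except that the tasks of $S$ have weight $z^*=2^{13}/R$. Then
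\[
2^{13|S|}\,\pi\,Z(V)\le Z'(V)\le2^{|S|}Z'(V\setminus S)=2^{|S|}Z(V\setminus S)\le2^{|S|}Z(V).\qedhere
\]
\end{proof}

The same branching process gives an exact sampler. Its recursive form is in the spirit of Anand and Jerrum \cite{AJ}.

\begin{lemma}\label{lem:sample}
The heap distribution can be sampled in expected polynomial time.
\end{lemma}

\begin{proof}
Let all weights be $z=1/R$. We describe a procedure $\Pile(U,j)$ that returns the empty heap with probability $Z(U\setminus\{j\})/Z(U)$, and each pyramid $P$ on $U$ with apex $j$ with probability $z^{|P|}Z(U-P)/Z(U)$. By the splitting behind \eqref{eq:split}, this is enough: call $\Pile(U,j)$, remove from $U$ the task $j$ and the tasks returned, and place a random heap on the remaining tasks above the result.

The procedure repeats the following trial until it returns.
\begin{enumerate}
\item With probability $1/2$, return the empty heap. With probability $z(\ell+1)$, go to step 2. Otherwise end the trial.
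\item Run the branching process. End the trial unless the outcome is $\tau(P)$ for a pyramid $P$ on $U$. If it is, continue with probability $z^{|P|}/\bigl(2z(\ell+1)\Pr[\tau(P)]\bigr)$, and otherwise end the trial. This number is explicit, and it is at most one by Lemma~\ref{lem:tree}.
\item Let $i_1,\dots,i_r$ be the tasks of $P$ other than $j$. Call $\Pile(U\setminus\{j,i_1,\dots,i_{q-1}\},i_q)$ for $q=1,\dots,r$. Return $P$ if all these calls return the empty heap.
\end{enumerate}
A trial reaches step 3 with a given $P$ with probability $z^{|P|}/2$. By induction on $|U|$, the probability of passing step 3 telescopes to $Z(U-P)/Z(U\setminus\{j\})$. So the possible outputs have probabilities in the required ratios.

The expected number of trials is at most $2$. The expected size of the branching process is at most $1/(1-2z\Gamma)\le2$. By induction on $|U|$, the expected total number of invocations of $\Pile$ is at most $1+2\cdot z(\ell+1)\cdot2\cdot2\le2$.
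\end{proof}

\section{Schedules with Few Unfinished Tasks}\label{sec:round}

We now give a waiting rule that preserves the heap distribution.

\begin{theorem}\label{thm:round}
For any $(\ell,w,c)$-system, we can find in expected polynomial time a random partial schedule of length $R=O(\ell+wc)$ whose set of unfinished tasks is $\frac1{16}$-spread.
\end{theorem}

\begin{proof}
Each task $j$ moves around a cycle of positions: first the pieces $(j,1),\dots,(j,\ell+1)$, then $R$ \emph{rest positions}, and then $(j,1)$ again. A \emph{state} consists of a heap on $V$ and a rest position for each task outside the heap. A heap $H$ belongs to $R^{|V|-|H|}$ states. So the heap of a uniformly random state has the heap distribution, and Lemma~\ref{lem:sample} lets us sample such a state.

Call a task \emph{free} if it is resting or if no arrow points into its piece. The \emph{update} of $j$ does nothing if $j$ is not free. If $j$ is free, the update moves it to its next position. If that position is a piece, it is placed above all the pieces that it meets.

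The states in which $j$ is free correspond bijectively to pairs formed by a state of the other tasks and a position of $j$. On these pairs, the update of $j$ rotates the position. Thus every update permutes the states, and preserves the uniform distribution.

A \emph{sweep} updates every task once, in a fixed order. Start from a uniformly random state and perform $R$ sweeps. When $j$ moves from $(j,x)$ to $(j,x+1)$ in sweep $t$, we say that it performs step $x$ in slot $t$.

Steps performed in the same slot are disjoint. Indeed, suppose that $j$ performs a step containing machine $M$, and that $i$ comes later in the sweep and its current step also contains $M$. The new footprint of $j$ contains the step just performed. So $j$ is placed above $i$, and it is still there when $i$ is updated. Hence $i$ does not move.

Suppose that $j$ is resting both at the start and at the end. A resting task moves in every sweep, so $j$ reaches $(j,1)$ within $R$ sweeps. To be resting at the end, it must then have performed all its steps in order. Keep the first such passage of each of these tasks, and discard everything else. This is a partial schedule, and every unfinished task lies in the first heap or in the last heap.

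Both heaps have the heap distribution. If all tasks of a nonempty set $S$ are unfinished, then at least half of them lie in one of the two heaps. By Theorem~\ref{thm:spread}, this has probability at most $2\cdot2^{|S|}\cdot2^{-6|S|}\le16^{-|S|}$.
\end{proof}

Lowering the failure probability costs time in proportion to the load, but not to the length of the tasks.

\begin{corollary}\label{cor:amp}
For any $(\ell,w,c)$-system and integer $k\ge1$, we can find, in expected time polynomial in the input and $k$, a random partial schedule of length $O(\ell+kwc)$ whose set of unfinished tasks is $4^{-k}$-spread.
\end{corollary}

\begin{proof}
Cut each task into $k$ segments of $\lceil\ell/k\rceil$ steps, padding if necessary. Perform $2k$ rounds. In each round, apply Theorem~\ref{thm:round} with fresh randomness to the next segments of all tasks that are not yet complete. These segments form a $(\lceil\ell/k\rceil,w,c)$-system, so the total length is $O(\ell+kwc)$.

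A task that is incomplete at the end has failed in at least $k$ rounds. There are at most $4^{k|S|}$ ways to name $k$ rounds for each task of a set $S$. Conditioning on one round after another, all the named failures occur with probability at most $16^{-k|S|}$.
\end{proof}

\paragraph{Remarks}
\begin{itemize}
\item Nothing is assumed about how often a task returns to a machine. This is how obstacle (b) is avoided.
\item We know nothing about the joint law of the first and last heaps. In particular, the proof does not show that all tasks finish with positive probability, and there is no dependency graph to which the LLL could be applied. The next section deals with this.
\end{itemize}

\section{Finishing Every Job When Lengths Are Equal}\label{sec:unit}

The aim of this section is the following statement.

\begin{theorem}\label{thm:unit}
A job shop with unit lengths and $\lb\le L$, where $L\ge4$, has a schedule of length $O(L\log\log L)$. One can be found in expected time polynomial in the input and $L$.
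\end{theorem}

There are two steps. We first build a partial schedule whose unfinished jobs form rare islands, using the shattering idea of Beck \cite{Beck}. We then glue independent copies of this partial schedule together. Put
\[
\lambda=\lceil\log L\rceil,\qquad s=10\lambda,\qquad t=s^4,\qquad \delta=\frac1{2t^4}.
\]
By raising $L$ to a suitable constant if necessary, we may assume that $t\le L$.

\subsection{A partial schedule with rare islands}

\begin{lemma}\label{lem:islands}
We can find in expected polynomial time a random partial schedule of length $O(L\log\log L)$, and a partition of its unfinished jobs into sets called \emph{islands}, with the following property. There is a nonnegative function $\omega$ on sets of jobs, depending only on the instance, such that
\begin{equation}\label{eq:joint}
\Pr[Q_1,\dots,Q_r\text{ are all islands}]\le\prod_{i=1}^r\omega(Q_i)
\end{equation}
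for all pairwise disjoint sets $Q_1,\dots,Q_r$, and such that for every job $j$,
\begin{equation}\label{eq:sum}
\sum_{Q\ni j}|Q|\,\omega(Q)\le L^{-7}.
\end{equation}
\end{lemma}

\begin{proof}
Let $p(j,M)$ be the number of operations of job $j$ on machine $M$. Call these operations \emph{heavy} if $p(j,M)>L/t$, and \emph{light} otherwise. In the \emph{heavy graph}, two jobs are adjacent if they have heavy operations on a common machine. A job has heavy operations on fewer than $t$ machines, and a machine has heavy operations from fewer than $t$ jobs. So this graph has maximum degree at most $t^2$. A connected set of $q$ jobs containing $j$ is the vertex set of a walk of length $2(q-1)$ from $j$. Hence there are at most $t^{4q}$ such sets.

For each machine $M$ and each integer $a\ge0$ with $2^a\le L/t$, let
\[
U(M,a)=\{j:\ 2^a\le p(j,M)<2^{a+1},\ p(j,M)\le L/t\},\qquad q_a=\left\lceil\frac{sL}{2^at}\right\rceil.
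\]
There are at most $\lambda$ values of $a$. We have $|U(M,a)|\le L/2^a$ and $s\le q_a\le L$.

\smallskip\noindent\emph{First phase.}
Apply Corollary~\ref{cor:amp} to all jobs, with the least $k$ for which $4^{-k}\le\delta$. This takes $O(L\log s)$ slots and leaves a $\delta$-spread set $F$ of unfinished jobs. Now remove islands from $F$, one at a time, for as long as one of the following kinds is available:
\begin{enumerate}
\item a set of $q_a$ jobs contained in some $U(M,a)$;
\item a connected set of $s$ jobs in the heavy graph.
\end{enumerate}
Let $F'$ be what remains, and call its components in the heavy graph \emph{clusters}. Each cluster has fewer than $s$ jobs. The number of light operations of $F'$ on any machine is at most
\begin{equation}\label{eq:light}
\sum_a2^{a+1}(q_a-1)\le\frac{2\lambda sL}{t}\le\frac L{s^2}.
\end{equation}

\smallskip\noindent\emph{Second phase.}
For each cluster separately, apply Corollary~\ref{cor:amp} with $k=\lceil\log s\rceil$. All its jobs finish with probability at least $1-s4^{-k}\ge1/2$. Repeat until they do. This gives each cluster a private schedule of length $O(L\log s)$, which ignores the other clusters.

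Turn each cluster into one task. This task has a step for each slot of the private schedule, namely the set of machines that perform light operations in that slot. By \eqref{eq:light}, these tasks form an $(O(L\log s),\,s,\,\lfloor L/s^2\rfloor)$-system. Apply Corollary~\ref{cor:amp} to it with $k=s$. We get a partial schedule of length $O(L\log s)$ whose set of unfinished clusters is $4^{-s}$-spread. These clusters are the islands of the third kind.

Replace every slot of this partial schedule by two slots. When a finished cluster performs a step, run the heavy operations of the corresponding private slot in the first of the two, and its light operations in the second. The operations of each job stay in order. Light operations do not collide, because simultaneous steps are disjoint and each private schedule is feasible. Heavy operations do not collide either, because all jobs of $F'$ with heavy operations on a given machine lie in one cluster. Running the second phase after the first gives total length $O(L\log s)=O(L\log\log L)$.

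\smallskip\noindent\emph{The probability bounds.}
Let $\omega(Q)$ be the sum of those of the following terms that apply:
\begin{itemize}
\item $\delta^{|Q|}$, if $Q$ is a set of $q_a$ jobs in some $U(M,a)$;
\item $\delta^{|Q|}$, if $Q$ is connected in the heavy graph and $|Q|=s$;
\item $4^{-s}\delta^{|Q|}$, if $Q$ is connected in the heavy graph and $|Q|<s$.
\end{itemize}
Fix disjoint sets $Q_1,\dots,Q_r$ and a kind for each. For them to be islands of these kinds, they must all lie in $F$, which has probability at most $\prod_i\delta^{|Q_i|}$. Given the first phase and the private schedules, those of the third kind must also be unfinished clusters. This contributes a factor of at most $4^{-s}$ for each of them. Summing over the kinds gives \eqref{eq:joint}.

A job lies in at most $L$ sets $U(M,a)$. Each of these has at most $(e|U(M,a)|/q_a)^{q_a}\le t^{q_a}$ subsets of size $q_a$. Since $t\delta\le t^4\delta=1/2$, the left side of \eqref{eq:sum} is at most
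\[
L\cdot L\,2^{-s}+s\,2^{-s}+4^{-s}\sum_{q\ge1}q2^{-q}\le2L^22^{-s}\le2L^{-8}\le L^{-7}.\qedhere
\]
\end{proof}

\subsection{Gluing independent partial schedules}

The number of jobs may be arbitrarily large compared with $L$, so some islands will usually occur. We let different jobs follow different partial schedules, in such a way that only two rounds are needed. The choice is made by the path argument of Lipschitz percolation \cite{DDGHS}. Alternating between two rounds is similar to the use of two palettes by Conley and Miller \cite{CM}.

\begin{proof}[Proof of Theorem~\ref{thm:unit}]
Let $H=\lceil\log n\rceil+1$. Take $H$ independent partial schedules from Lemma~\ref{lem:islands}, and call them layers $1,\dots,H$. Define two types of moves between pairs $(j,h)$, where $j$ is a job and $1\le h\le H+1$:
\begin{itemize}
\item an \emph{up move} from $(j,h)$ to $(i,h+1)$, if $h\le H$ and $i,j$ lie in the same island of layer $h$;
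\item a \emph{down move} from $(j,h)$ to $(i,h-1)$, if $h\ge2$ and $i,j$ use a common machine.
\end{itemize}
Both allow $i=j$. Let $h(j)$ be the largest $h$ for which $(j,h)$ can be reached from a pair of height $1$.

Suppose that height $H+1$ can be reached, and take a shortest sequence of moves that does so. It uses no island of any layer twice, since two such up moves and everything between them could be replaced by one up move. So the islands that it uses in any one layer are disjoint. If it has $u$ up moves, then it has $u-H$ down moves.

There are $n$ choices for the start and at most $4^u$ choices for the pattern of ups and downs. A down move has at most $L^2$ possible endpoints. An up move from job $j$ is specified by a set $Q\ni j$ and an endpoint in $Q$. By \eqref{eq:joint}, \eqref{eq:sum} and the independence of the layers, the probability that height $H+1$ can be reached is at most
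\[
n\sum_{u\ge H}\bigl(4\cdot L^2\cdot L^{-7}\bigr)^u\le n\sum_{u\ge H}4^{-u}\le\frac12.
\]
If it can be reached, draw all layers again.

We may now assume that $h(j)\le H$ for every $j$. By maximality, no up move leaves $(j,h(j))$, so $j$ is finished in layer $h(j)$. The down moves show that $|h(i)-h(j)|\le1$ whenever $i$ and $j$ use a common machine.

Let each job $j$ follow its schedule in layer $h(j)$. First run all jobs with odd $h(j)$ simultaneously, and then all jobs with even $h(j)$. Two jobs in the same round that use a common machine follow the same layer, so they do not collide. The total length is twice that of one layer.
\end{proof}

\section{The Makespan of a General Job Shop}\label{sec:general}

We now return to operations of arbitrary lengths.

\subsection{Algorithm}

We give each scale of operation length its own intervals of time. Such use of dyadic intervals goes back to \cite{SSW,GPSS}. Very short operations are grouped by the method of Shmoys and Tardos \cite{ST}, which keeps $n$ and $m$ out of the bound.

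\begin{lemma}\label{lem:reduce}
Given a job shop and a number $B\ge\lb$, we can construct in polynomial time a job shop with the same set of jobs and unit lengths, whose job lengths and machine loads are at most $7\mu$, with the following property. A schedule of length $T$ for any set of jobs in the new shop can be converted, in time polynomial in the input and $T$, into a schedule of length $O\bigl((1+T/\mu)B\log\mu\bigr)$ for those jobs in the original shop.
\end{lemma}

\begin{proof}
Let $\theta=B/\mu$ and $d=\lceil\log\mu\rceil$. An operation of length $p$ has \emph{level} $0$ if $p\le\theta$. It has level $i\in\{1,\dots,d\}$ if $2^{i-1}\theta<p\le2^i\theta$.

Replace an operation of level $i\ge1$ on machine $M$ by $3\cdot2^i$ consecutive unit operations on a new machine $(M,i)$. Note that $3\cdot2^i<6p/\theta$.

Sort the level-$0$ operations of each machine $M$ by decreasing length, and cut the list into groups of $\mu$, the last of which may be smaller. Give each group a new machine, and replace each operation in the group by one unit operation on that machine. An operation in any group after the first is no longer than the average of the previous group. So any selection of at most one operation from each group of $M$ has total length at most
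\begin{equation}\label{eq:short}
\theta+B/\mu=2\theta.
\end{equation}
In the new shop, job lengths are at most $\mu+6\mu$ and machine loads are at most $6\mu$.

Take a schedule of length $T$ for some jobs of the new shop. Round $T$ up to a multiple $T'\le T+2\mu$ of $2^d$. For each $i\le d$, divide the $T'$ slots into \emph{blocks of level $i$}, each consisting of $2^i$ consecutive slots. We assign every original operation of these jobs to a block of its own level.

An operation of level $0$ is assigned to the slot of its unit operation. For an operation of level $i\ge1$, call a block of level $i$ \emph{available} if it lies strictly between the two blocks of that level containing its first and its last unit operation. The available blocks contain at least $2^i$ of its unit operations. A block contains at most $2^i$ unit operations on machine $(M,i)$. So any $r$ operations of level $i$ on $M$ have at least $r$ available blocks between them. By Hall's theorem, the operations of level $i$ on $M$ can be assigned to distinct available blocks. The blocks assigned to the successive operations of a job are disjoint and occur in the right order.

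Now list the blocks of all levels in order of their first slots, breaking ties arbitrarily. Lay out intervals of real time in this order, one of length $2^{i+1}\theta$ for each block of level $i$. Perform each operation in the interval of its block. For $i\ge1$, a machine has at most one operation in such an interval, and it fits. For $i=0$, a machine has at most one operation from each of its groups, and these fit by \eqref{eq:short}. The operations of each job lie in distinct intervals, in the right order. The total length is $2(d+1)\theta T'$.
\end{proof}

\begin{theorem}\label{thm:main}
There is a randomized algorithm that, given any job shop with at most $\mu$ operations per job, runs in expected polynomial time and always returns a non-preemptive schedule of length $O(\lb\log\mu\log\log\mu)$.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:reduce} with $B=\lb$. Schedule the new shop by Theorem~\ref{thm:unit} with $L=7\mu$, so that $T=O(\mu\log\log\mu)$, and convert the schedule back.
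\end{proof}

\subsection{A logarithm is necessary}

As in \cite{FS,MS}, we use jobs that work at different frequencies. Allowing repeated visits lets us keep the ratio between successive frequencies constant.

\begin{theorem}\label{thm:lower}
For every $d\ge1$ there is a job shop with $\mu\le\lb\le2d4^d$ in which every schedule has length at least $d\cdot\lb/3$.
\end{theorem}

\begin{proof}
Take machines $M_1,\dots,M_d$ and jobs $1,\dots,d$, and put $P=d4^d$. Job $i$ consists of $4^{d-i}$ repetitions of the following pattern: a \emph{long} operation of length $d4^i$ on $M_i$, followed by one unit operation on each of $M_{i+1},\dots,M_d$. The long operations of each job have total length $P$. The unit operations add at most $P$ to any job or machine. So $\lb\le2P$.

Fix a schedule, and let $i<k$. Between any two long operations of job $i$ there is an operation on $M_k$. Hence a long operation of job $k$, which occupies $M_k$ without interruption, overlaps at most one long operation of job $i$. The total time during which both jobs perform long operations is therefore at most $4^{d-k}\cdot d4^i=4^{i-k}P$.

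Summing over $i<k$, job $k$ spends time at least $2P/3$ on long operations while no job of smaller index performs a long operation. These sets of times are disjoint for different $k$. So the schedule has length at least $2dP/3\ge d\cdot\lb/3$.
\end{proof}

\section{Beyond the Makespan}\label{sec:sum}

Give each job $j$ a weight $\alpha_j\ge0$, and let $f_j$ be the time at which it finishes. We now minimize $\sum_j\alpha_jf_j$. For this objective, linearity of expectation replaces the work of Section~\ref{sec:unit}, and the factor $\log\log\mu$ disappears. We use the standard interval-indexed linear program \cite{HSSW,QS}.

\begin{theorem}\label{thm:sum}
There is a randomized algorithm that, given any job shop with at most $\mu$ operations per job, runs in expected polynomial time and returns a non-preemptive schedule with $\mathbb E\bigl[\sum_j\alpha_jf_j\bigr]=O(\log\mu)\cdot\OPT$.
\end{theorem}

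\begin{proof}
Let $p(j,M)$ be the total length of the operations of $j$ on $M$. Let $r$ range from $0$ up to the first integer $r_{\max}$ for which $2^{r_{\max}}$ is at least the total length of all operations. Use variables $y_{jr}\ge0$, with $y_{jr}=0$ if job $j$ is longer than $2^r$. Minimize $\sum_j\alpha_j\sum_r2^{r-1}y_{jr}$ subject to
\[
\sum_ry_{jr}=1\quad\text{for all }j,\qquad
\sum_jp(j,M)\sum_{r'\le r}y_{jr'}\le2^r\quad\text{for all }M,r.
\]
Setting $y_{jr}=1$ when $2^{r-1}<f_j\le2^r$ in an optimal schedule shows that the minimum is at most $\OPT$.

Take an optimal solution, and let $r(j)$ be the least $r$ with $\sum_{r'\le r}y_{jr'}\ge1/2$. Then $2^{r(j)}\le4\sum_r2^{r-1}y_{jr}$, so $\sum_j\alpha_j2^{r(j)}\le4\,\OPT$. For every $r\ge0$, the jobs with $r(j)\le r$ have lengths at most $2^r$, and they put load at most $2^{r+1}$ on each machine.

Run stages $r=0,1,2,\dots$ until all jobs are finished. In stage $r$, take the unfinished jobs with $r(j)\le r$. Apply Lemma~\ref{lem:reduce} to them with $B=2^{r+1}$, and apply Theorem~\ref{thm:round} to the resulting $(7\mu,1,7\mu)$-system. The stage has length $O(2^r\log\mu)$. Whatever happened before, it finishes each of its jobs with probability at least $15/16$. Hence
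\[
\mathbb E[f_j]\le\sum_{q\ge0}16^{-q}\cdot O\bigl(2^{r(j)+q}\log\mu\bigr)=O\bigl(2^{r(j)}\log\mu\bigr).
\]
The expected number of stages is $r_{\max}+O(\log n)$.
\end{proof}

\smallskip\noindent\textbf{Remark.}
The gap of this linear program is $\Theta(\log\mu)$. The proof of Theorem~\ref{thm:lower} applies to any $q$ of the $d$ jobs in that instance, and shows that they cannot all be finished before time $2qP/3$. With unit weights, the optimum is therefore $\Omega(d^2P)$. The linear program has value $O(dP)$, since every job can be assigned to the first $r$ with $2^r\ge\lb$.

\end{document}
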